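\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\wh}{\widehat}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\art}{art}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\No}{N}
\DeclareMathOperator{\Tr}{Tr}

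\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Thm}{Theorem}

\title[Anticyclotomic $p$-adic $L$-functions in rank two]{Leading terms of anticyclotomic $p$-adic $L$-functions in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the anticyclotomic $p$-adic $L$-function attached to an elliptic curve over $\Q$ of root number $-1$ and an imaginary quadratic field in the definite setting.
For every prime of good ordinary reduction we express the derivative of its square root as the $p$-adic height pairing of two Heegner points.
This proves the leading term conjecture of Bertolini and Darmon, with the analytic order of the Tate--Shafarevich group, whenever the curve and its quadratic twist both have analytic rank one.
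The formula holds exactly and not only up to a $p$-adic unit.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
In \cite{BD96} Bertolini and Darmon proposed an analogue of the Birch and Swinnerton-Dyer conjecture for an elliptic curve $E/\Q$ along the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $K$.
If the sign of $L(E/K,s)$ is $+1$, they construct a $p$-adic $L$-function $L_p(s)$ from special points on a definite quaternion algebra, and they predict that its leading term is given by the anticyclotomic $p$-adic regulator of $E(K)$.
They proved exceptional zero cases of their conjecture in \cite{BD98} and \cite{BD99}.
Disegni extended the conjecture to several variables and established it, under mild conditions, when $E/K$ has analytic rank at most one (cf.~\cite{Di}).

In higher rank the available tool is Iwasawa theory.
It bounds the order of vanishing and relates $L_p$ to a characteristic ideal (cf.~\cite{BD05}, \cite{BLV}).
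A main conjecture is an equality of ideals, so by itself it determines a leading term only up to a $p$-adic unit; see \cite{AC} and \cite{Sa} for results of this kind in the indefinite setting.
At a prime of good reduction a regulator first enters the leading term of $L_p$ in rank two, and it can be non-zero only if $E$ and its twist $E^{D}$ by $K$ have rank one each.
The purpose of this article is to prove the exact formula in this case.

We assume that the discriminant $D$ of $K$ is prime to the conductor $N$ of $E$.
We also assume that the part of $N$ which is inert in $K$ is a squarefree product of an odd number of primes, and that $E/\Q$ has root number $-1$.
For every prime $p$ of good ordinary reduction we show that
\begin{itemize}
\item the derivative of the theta element of conductor $p^n$ is governed by the class of the intersection ideal of two Heegner divisors on $X_0(N)$ (see Theorem \ref{ideal}),
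\item the derivative of the square root of $L_p$ is a multiple of the anticyclotomic height pairing of two Heegner points (see Theorem \ref{derivative}) and
\item if $L(E,s)$ and $L(E^{D},s)$ have simple zeros at $s=1$, then
$$
L_p''(0)=\EE_p^{2}\cdot\frac{\sqrt{|D|}\,L''(E/K,1)}{\Omega_{E/K}\,\Reg_\infty(E/K)}\cdot\Reg_\rho(E/K),
$$
where $\EE_p$ is the usual Euler factor and the quotient is rational (see Theorem \ref{main}).
\end{itemize}
The prime $p$ may be split, inert or ramified in $K$, and it may be equal to $2$.
No hypothesis on $E[p]$ or on the non-degeneracy of a height pairing is needed.

The proof rests on an instance of the Artin formalism.
We choose auxiliary discriminants $a<0<b$ and group $D$, $a$ and $b$ in two ways.
The discriminants $D$ and $ab$ give special points on the definite quaternion algebra, while $Db$ and $a$ give Heegner points on $X_0(N)$.
The two pairs generate two CM extensions of the same real quadratic field $F=\Q(\sqrt{Dab})$, and there is a two-dimensional Artin representation of $F$ which is induced from both.
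We compute both sides of Theorem \ref{ideal} in terms of its Dirichlet coefficients.

Section 1 recalls the $p$-adic $L$-function and the height pairing.
In Section 2 we introduce the auxiliary points and attach a hermitian lattice to each pair.
Intersecting Heegner divisors of coprime discriminants is the method of Gross, Kohnen and Zagier (cf.~\cite{GKZ}).
We use it in the refined form of Howard and Yang (cf.~\cite{HY}), from whom we take the counting of orbits and the deformation lengths.

Section 3 contains the comparison.
The anticyclotomic height distinguishes a prime of $K$ from its conjugate.
We therefore need the intersection ideal itself and not only its norm, and Proposition \ref{frobenius} provides the necessary reciprocity law.
Forms of weight one which are induced from several quadratic fields go back to Hecke.
For the role of weight one forms and of twists in the factorization of CM values see \cite{BY}, \cite{Eh} and \cite{BLY}.
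A formula of Gross--Kohnen--Zagier type for the circle pairing over a real quadratic field, which is an archimedean relative of Theorem \ref{derivative}, was conjectured in \cite{BD04}.

In Section 4 we pass to the limit over $n$.
As in Perrin-Riou's $p$-adic Gross--Zagier formula (cf.~\cite{PR}), the local heights at $p$ disappear because one of the divisors is a norm.

\bigskip
\textbf{Notations.}
Number fields are subfields of $\overline{\Q}\subset\C$, and $c$ is complex conjugation.
We write $G_k$ for the absolute Galois group of a field $k$.
For an abelian group $A$ we put $A_q=A\otimes\Z_q$ and $\wh{A}=A\otimes\wh{\Z}$.
A superscript $\ell$ on an adelic object means that the components above $\ell$ are omitted.
The reciprocity map $\art$ sends uniformizers to arithmetic Frobenius elements, and we use it to view Galois characters as characters of the finite ideles.
For a fundamental discriminant $d$ we denote by $\chi_d$ the character of $\Q(\sqrt d)$ and by $E^{d}$ the twist of $E$ by $\chi_d$.

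\section{Preliminaries}
We fix an elliptic curve $E/\Q$ of conductor $N$ with newform $\sum a_m e^{2\pi i mz}$ and a modular parametrization $\pi\colon X_0(N)\to E$ which maps $\infty$ to $0$.
Let $K$ be an imaginary quadratic field of discriminant $D$ prime to $N$.
Write $N=N^{+}N^{-}$, where the primes dividing $N^{+}$ split in $K$ and those dividing $N^{-}$ are inert.
We assume throughout that $N^{-}$ is squarefree and has an odd number of prime factors.

Let $p$ be a prime of good ordinary reduction and $\alpha\in\Z_p^{\ast}$ the unit root of $X^2-a_pX+p$.
We put
$$\EE_p=(1-\alpha^{-1})(1-\chi_D(p)\alpha^{-1}).$$
Let $\Omega$ be $8\pi^2$ times the Petersson norm of the newform on $\Gamma_0(N)$ with respect to $dx\,dy$.
It is a rational multiple of the period $\Omega_{E/K}$ in the Birch and Swinnerton-Dyer conjecture for $E/K$.

\subsection{The anticyclotomic $p$-adic $L$-function}
Let $B$ be the definite quaternion algebra of discriminant $N^{-}$, let $R\subset B$ be an Eichler order of level $N^{+}$ and put $X=B^{\ast}\backslash\wh{B}^{\ast}/\wh{R}^{\ast}$.
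For $g\in\wh B^{\ast}$ let $\|g\|\in\Q_{>0}$ be the generator of $\Nrd(g)\wh\Z$.
The group $\Z[X]$ carries a pairing and self-adjoint Hecke operators $T_m$, for $m$ prime to $N$, such that
\begin{align}\label{brandt}
\pair{T_m[g],[h]}=\tfrac12\,\bigl|\{v\in B\cap h\wh{R}g^{-1}\ :\ \Nrd(v)\,\|g\|/\|h\|=m\}\bigr|.
\end{align}
Up to scaling there is a unique non-zero function $f\colon X\to\Z$ with $f\circ T_m=a_mf$.
We put $\pair{f,f}=\sum_{x\in X}f(x)^2/\pair{x,x}$.

Let $\OO_{p^n}\subset K$ be the order of conductor $p^n$.
Put $\Gamma_n=\Pic(\OO_{p^n})$ and $\Gamma=\varprojlim\Gamma_n$.
We fix an embedding $\iota_1\colon K\to B$ and elements $g_n\in\wh B^{\ast}$ with $\iota_1^{-1}(g_n\wh Rg_n^{-1})=\OO_{p^n}$.
We require that $g_n$ is independent of $n$ away from $p$, and that $g_nR_pg_n^{-1}=\End(\OO_{p^n}\otimes\Z_p)$ under a fixed identification $B_p=\End_{\Q_p}(K_p)$ extending $\iota_1$.
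The Gross points $x_n(t)=[\iota_1(t)g_n]$, $t\in\Gamma_n$, satisfy
$$T_px_n(t)=x_{n-1}(t)+\sum_{t'\mapsto t}x_{n+1}(t')\qquad(n\geq1).$$
Hence there is a measure $\mu$ on $\Gamma$ which gives the fibre over $t\in\Gamma_n$ the mass $\alpha^{-n}\bigl(f(x_n(t))-\alpha^{-1}f(x_{n-1}(t))\bigr)$ for all $n\geq 1$.

We fix a continuous homomorphism $\rho\colon\Gamma\to\Z_p$.

\begin{Def}
For $s\in p^2\Z_p$ we put
$$\Theta(s)=\int_\Gamma\exp(s\rho(t))\,d\mu(t)\quad\text{and}\quad L_p(s)=\frac{\Omega}{\Omega_{E/K}}\cdot\frac{\Theta(s)\Theta(-s)}{\pair{f,f}}.$$
\end{Def}

This is the function of \cite{BD96}, normalized by the N\'eron period as in \cite{Di}.
Indeed, the explicit Waldspurger formula (\cite{CST}, Theorem 1.2) gives
\begin{align}\label{value}
L_p(0)=\EE_p^2\,\sqrt{|D|}\,L(E/K,1)/\Omega_{E/K}.
\end{align}
At a ring class character of conductor $p^n>1$ the same formula holds with the twisted $L$-value and with $p^n\alpha^{-2n}$ in place of $\EE_p^2$.

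For $n\geq 2$ every element of $1+p^n\OO_{K,p}$ is a $p^{n-2}$-th power.
Therefore $\rho$ induces a homomorphism $\Gamma_n\to\Z/p^{n-2}\Z$.
We choose lifts $\tilde t\in\Gamma$ of the elements $t\in\Gamma_n$ and put $\vartheta_n=\sum_{t\in\Gamma_n}f(x_n(t))\rho(\tilde t)$.

\begin{Lem}\label{limit}
We have $\Theta'(0)=(1-p\alpha^{-2})\lim_n\alpha^{-n}\vartheta_n$.
\end{Lem}
\begin{proof}
The Riemann sum of level $n$ for $\int\rho\,d\mu$ shows that
$$\Theta'(0)\equiv\alpha^{-n}(\vartheta_n-p\alpha^{-1}\vartheta_{n-1})\bmod p^{n-3}.$$
The numbers $\delta_n=\alpha^{-n}\vartheta_n-\Theta'(0)/(1-p\alpha^{-2})$ thus satisfy $\delta_n\equiv p\alpha^{-2}\delta_{n-1}\bmod p^{n-3}$, and so they tend to zero.
\end{proof}

\subsection{$p$-adic heights}\label{heights}
We recall the canonical pairing of Mazur and Tate (cf.~\cite{MT}).
Let $M$ be a finite extension of $K$, and let $\rho_\lambda\colon M_\lambda^{\ast}\to\Z_p$ be the local components of $\rho\circ\No_{M/K}$.
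Let $\PP$ be the Poincar\'e biextension of $E\times E$ by $\mathbb{G}_m$.
For every finite place $\lambda$ there is a canonical function $\ord_\lambda\colon\PP(M_\lambda)\to\Q$, which is additive for both partial group laws and extends the valuation on $\mathbb{G}_m$.
At a place of good reduction it vanishes precisely on the integral points.

Let $\lambda$ divide $p$.
Since $E$ is ordinary, the restriction of $\PP$ to the product of the formal groups has a unique trivialization.
Over every finite extension $H$ of $M_\lambda$ it gives a Galois equivariant map $\varsigma$ from the integral points of this restriction to $\OO_H^{\ast}$, which is multiplicative for both laws.
There is a unique function $\psi_\lambda\colon\PP(M_\lambda)\to\Q_p$ which is additive for both laws and extends $\rho_\lambda$ and $\rho_\lambda\circ\varsigma$.
For $\xi\in\PP(M)$ above $(P,Q)$ one defines
\begin{align}\label{height}
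\pair{P,Q}_{\rho,M}=\sum_{\lambda\nmid p}\ord_\lambda(\xi)\,\rho(\No_{M/K}\lambda)+\sum_{\lambda\mid p}\psi_\lambda(\xi).
\end{align}
We write $\pair{\ ,\ }_\rho$ if $M=K$.
This pairing is symmetric and changes its sign when $c$ is applied to both arguments.
On $E(K)\otimes\Q$ we have $\pair{\ ,\ }_{\rho,M}=[M:K]\pair{\ ,\ }_\rho$.
We denote by $\Reg_\rho(E/K)$ the discriminant of $\pair{\ ,\ }_\rho$ on $E(K)$ modulo torsion, and by $\Reg_\infty(E/K)$ that of the N\'eron--Tate pairing over $K$.

We need the following consequence of the functoriality of biextensions and of N\'eron's theory (cf.~\cite{MT} and \cite{Gr}).
Let $Z$ and $Z'$ be divisors of degree zero on $X_0(N)_M$ with disjoint supports.
Suppose that the class of $Z'$ is $\pi^{\ast}Q$ for a given $Q\in E(M)$.
Then there is an element $[Z,Z']\in\PP(M)$ above $(\pi_\ast Z,Q)$, which is additive in $Z$ and compatible with field extensions and Galois actions.
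The number $\ord_\lambda[Z,Z']$ is N\'eron's local symbol.
In particular, it is the intersection number of the closures of $Z$ and $Z'$ on a regular model, provided that the closure of $Z$ has degree zero on every component of the fibre at $\lambda$.
This fixes a sign convention, which plays no role in our results.

\begin{Lem}\label{norms}
Let $\lambda\mid p$, let $H/M_\lambda$ be a finite Galois extension and let $k\geq1$ annihilate the points of $E$ over the residue field of $H$.
Let $\xi\in\PP(H)$ be an integral point above $(P,Q)$ with $Q\in E(M_\lambda)$, and let $\No\xi$ be the sum of its conjugates in the first variable.
Then
$$k^2\psi_\lambda(\No\xi)\in\rho_\lambda(\No_{H/M_\lambda}\OO_H^{\ast}).$$
\end{Lem}
\begin{proof}
Multiplying $\xi$ by $k$ in both variables we get a point $\xi_k$ above the formal groups.
We have $k^2\psi_\lambda(\No\xi)=\psi_\lambda(\No\xi_k)=\rho_\lambda(\No_{H/M_\lambda}\varsigma(\xi_k))$.
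\end{proof}

\section{Pairs of special points}
From here on, with the exception of Corollary \ref{converse}, we assume that $E/\Q$ has root number $-1$.
Since $\chi_D(-N)=1$, the same is true for $E^{D}$.

\subsection{Auxiliary fields}
\begin{Lem}\label{twists}
There are fundamental discriminants $a<-4$ and $b>1$, prime to each other and to $NDp$, such that
\begin{itemize}
\item all primes dividing $NDp$ split in $\Q(\sqrt a)$,
\item in $\Q(\sqrt b)$ all primes dividing $N^{+}Dp$ split and those dividing $N^{-}$ are inert, and
\item $L(E^{a},1)\cdot L(E^{b},1)\neq0$.
\end{itemize}
\end{Lem}
\begin{proof}
The local conditions give $\chi_a(-N)=\chi_b(-N)=-1$, so both twists have root number $+1$.
By \cite{FH}, Theorem B, a family of quadratic twists which is defined by finitely many local conditions and has root number $+1$ contains infinitely many members with non-zero central value.
We first choose $a$ and then $b$.
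\end{proof}

We fix such a pair and put $F=\Q(\sqrt{Dab})$, $M=\Q(\sqrt D,\sqrt a,\sqrt b)$ and
\begin{align*}
K_1&=K, & K_2&=\Q(\sqrt{ab}), & \KK&=K_1K_2=F(\sqrt D),\\
K_1'&=\Q(\sqrt{Db}), & K_2'&=\Q(\sqrt a), & \KK'&=K_1'K_2'=F(\sqrt a).
\end{align*}
The field $F$ is real, and we denote its different by $\fD$.
In each row the two discriminants are coprime.
Hence $\KK$ and $\KK'$ are CM extensions of $F$, and $M=\KK\KK'$ is unramified over $F$ at all finite places.
The primes dividing $N$ split in $K_1'$, $K_2'$ and $F$, and they decompose in $K_2$ as they do in $K$.

We call a rational prime $\ell$ \emph{active} if it splits in $K$ but neither in $K_1'$ nor in $K_2'$.
We use the same word for the primes above $\ell$.

\begin{Lem}\label{active}
A prime $\p$ of $F$ which is inert in $\KK'$ does not divide $NDp$.
A prime $\p$ is active if and only if it is inert in $\KK'$ and split in $\KK$.
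In this case $\p$ has residue degree one, and both primes $\fP$ of $\KK$ above $\p$ are inert in $M$.
If $\lambda=\fP\OO_M$, then $\fl_\lambda=\No_{\KK/K}\fP$ is a prime of $K$ and $\No_{M/K}\lambda=\fl_\lambda^2$.
\end{Lem}
\begin{proof}
The first claim holds because $a$ is a square at the primes dividing $NDp$.
If $\p\mid\ell$ is inert in $\KK'$, then $a$ and $Db$ are non-squares in $\Q_\ell$.
Suppose conversely that they are non-squares.
At least one of them defines the unramified quadratic extension, so $F_\p$ is equal to $\Q_\ell$ or ramified.
Thus $\p$ has residue degree one and is inert in $\KK'$.
As $\ell\nmid D$, the prime $\p$ splits in $\KK$ if and only if $\ell$ splits in $K$.
The remaining claims follow from $\KK_\fP=F_\p$.
\end{proof}

\subsection{Counting orbits}
Until the end of Section 3 we fix $n\geq1$.
Everything in this subsection applies to both rows above; we write it down for the first and use primes for the second.
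The arguments are those of \cite{HY}, Section 2, adapted to a non-maximal order.

Let $\OO_1\subset K_1$ be the order of conductor $p^n$, let $\OO_2\subset K_2$ be the maximal order and put $\OO=\OO_1\otimes\OO_2\subset\KK$.
The order $\OO$ is maximal away from $p$, and $\OO_1^{\ast}=\OO_2^{\ast}=\{\pm1\}$.
Consider the tori over $\Q$ with rational points
$$T(\Q)=\{(t_1,t_2)\in K_1^{\ast}\times K_2^{\ast}:\No t_1=\No t_2\},\qquad S(\Q)=\{x\in\KK^{\ast}:x\bar x=1\}.$$
The kernel of the homomorphism $\eta\colon T\to S$, $\eta(t)=t_1t_2/\No t_1$, is the diagonal $\mathbb{G}_m$.
We have
\begin{align}\label{eta}
\eta(\No_{\KK/K_1}x,\No_{\KK/K_2}x)=x/\bar x.
\end{align}
By Hilbert's Theorem 90, $\eta$ is therefore surjective on rational and on adelic points.
Let $U=\prod_qU_q$ be the image under $\eta$ of $U_T=T(\wh\Q)\cap(\wh\OO_1^{\ast}\times\wh\OO_2^{\ast})$.

\begin{Lem}\label{tori}
\begin{enumerate}[(a)]
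\item The natural maps
$$\Pic(\OO_1)\times\Pic(\OO_2)\longleftarrow T(\Q)\backslash T(\wh\Q)/U_T\xrightarrow{\ \eta\ }S(\Q)\backslash S(\wh\Q)/U$$
are isomorphisms, and $S(\Q)\cap U=\{\pm1\}$.
\item For $q\neq p$ we have $U_q=S(\Q_q)\cap\OO_q^{\ast}$.
\end{enumerate}
\end{Lem}
\begin{proof}
At every prime one of the two orders is maximal and unramified.
So, given ideles $t_1$ and $t_2$, we may change them by units to achieve $\No t_1/\No t_2=r\in\Q_{>0}$.
The quaternary form $\No\gamma_2-r\No\gamma_1$ on $K_1\oplus K_2$ is then isotropic at all places, hence over $\Q$.
This shows that the left map is surjective.
If $(\gamma_1u_1,\gamma_2u_2)\in T(\wh\Q)$ with $\gamma_i\in K_i^{\ast}$ and $u_i\in\wh\OO_i^{\ast}$, then $\No\gamma_1/\No\gamma_2\in\Q_{>0}\cap\wh\Z^{\ast}=\{1\}$.
This shows that it is injective.

The kernel $\wh\Q^{\ast}=\Q^{\ast}\wh\Z^{\ast}$ of $\eta$ lies in $T(\Q)U_T$.
Hence the right map is bijective, and $S(\Q)\cap U=\eta(\OO_1^{\ast}\times\OO_2^{\ast})=\{\pm1\}$.
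Since $\KK/F$ is unramified, a unit of norm one in $\OO_q$ has the form $x/\bar x$ with a unit $x$.
So (b) follows from \eqref{eta}.
\end{proof}

We denote the group in (a) by $\mathcal{C}$ and represent its elements by $t\in T(\wh\Q)$.
Let $V$ be a one-dimensional $\KK$-vector space with a non-degenerate quadratic form $\deg\colon V\to\Q$ for which $\bar x$ is adjoint to $x\in\KK$.
There is a unique map $Q\colon V\to F$ with $\Tr_{F/\Q}\circ\,Q=\deg$ and $Q(xv)=x\bar xQ(v)$.

\begin{Lem}\label{unfold}
Suppose that $\deg$ is positive definite.
Let $\Lambda\subset\wh V$ be a compact open $\wh\OO$-submodule and $\Phi$ a function on $\mathcal C$ with values in an abelian group.
If $\nu=Q(v_\nu)$ with $0\neq v_\nu\in V$, then
$$\sum_{t\in\mathcal C}\tfrac12\bigl|\{v\in V\cap\eta(t)\Lambda:Q(v)=\nu\}\bigr|\cdot\Phi(t)=\sum_{w\in\Lambda/U,\ Q(w)=\nu}\Phi(v_\nu/w).$$
\end{Lem}
\begin{proof}
The vectors in $V$ with $Q(v)=\nu$ are the $\gamma v_\nu$ with $\gamma\in S(\Q)$.
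As $t$ runs through $\mathcal C$ and $\gamma$ through $S(\Q)/\{\pm1\}$, the element $\eta(t)\gamma^{-1}$ runs through $S(\wh\Q)/U$.
Put $w=\eta(t)^{-1}\gamma v_\nu$.
\end{proof}

\subsection{Gross points and Heegner points}\label{points}
The genus characters
$$\chi=\chi_a\circ\No\colon\Pic(\OO_2)\to\{\pm1\}\quad\text{and}\quad\chi'=\chi_D\circ\No\colon\Pic(\OO_1')\to\{\pm1\}$$
are non-trivial and unramified.
We also view them as characters of $\mathcal C$ and $\mathcal C'$.

Choose $\iota_2\colon K_2\to B$ and $h\in\wh B^{\ast}$ with $\iota_2^{-1}(h\wh Rh^{-1})=\OO_2$ and put
$$Y=\sum_{t\in\Pic(\OO_2)}\chi(t)\,[\iota_2(t)h]\in\Z[X].$$
We let $\KK$ act on $V=B$ by $(t_1t_2)\cdot v=\iota_2(t_2)v\iota_1(\bar t_1)$, and we set
$$\deg(v)=\Nrd(v)\,\|g_n\|/\|h\|,\qquad\Lambda=h\wh Rg_n^{-1}.$$

For $i=1,2$ fix an ideal of the maximal order of $K_i'$ with quotient $\Z/N\Z$, and let $\n_i$ be its intersection with $\OO_i'$.
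We get Heegner points
$$x_n'(t)=(\C/t\OO_1'\to\C/t\n_1^{-1}),\qquad y'(t)=(\C/t\OO_2'\to\C/t\n_2^{-1})$$
on $X_0(N)$ and divisors
$$Z_n=\sum_{t\in\Pic(\OO_1')}\chi'(t)\,x_n'(t),\qquad Y'=\sum_{t\in\Pic(\OO_2')}y'(t).$$
The definition of $Z_n$ also makes sense for $n=0$.
The divisor $Z_n$ has degree zero and is defined over $K_1'(\sqrt D)$, and $Y'$ is defined over $K_2'$.
So both are defined over $M$.

We let $\KK'$ act on $V'=\Hom_\Q(K_1',K_2')$ by $(t_1t_2)\cdot v=t_2\circ v\circ\bar t_1$.
Let $\deg$ be the determinant with respect to positively oriented bases of $\OO_1'$ and $\OO_2'$, and put
$$\Lambda'=\{v\in\wh V':v(\wh\OO_1')\subseteq\wh\OO_2'\ \text{and}\ v(\wh\n_1^{-1})\subseteq\wh\n_2^{-1}\}.$$
The form $\deg$ on $V'$ has signature $(2,2)$.
Hence every non-zero value of $Q'$ is positive at one real place of $F$ and negative at the other.

Both $a$ and $b$ are squares in $\Q_p$.
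For $r\in\Q_p$ with $r^2=b$ the assignments $\sqrt D\mapsto\sqrt{Db}/r$ and $\sqrt{ab}\mapsto r\sqrt a$ define isomorphisms
\begin{align}\label{atp}
K_{1,p}\cong K_{1,p}',\qquad K_{2,p}\cong K_{2,p}',\qquad\KK_p\cong\KK_p'.
\end{align}
The last one is $F_p$-linear and identifies $\OO_p$ with $\OO_p'$ and $U_p$ with $U_p'$.

\begin{Lem}\label{lattices}
For a suitable choice of $h$, independent of $n$, we have $\Lambda=\wh\OO e$ and $\Lambda'=\wh\OO'e'$ for elements $e$ and $e'$ with $Q(e)=Q'(e')$.
The idele $\beta=Q(e)\in\wh F^{\ast}$ generates $\fD^{-1}$ away from $Np$.
\end{Lem}
\begin{proof}
Let $q\neq p$.
As $\OO_q$ is maximal, $\Lambda_q$ has a generator $e_q$.
The quotient of the dual lattice by $\Lambda_q$ is isomorphic to $\OO_q/Q(e_q)\fD\OO_q$.
Up to a unit factor in the quadratic form, $\Lambda_q$ is isometric to $R_q$.
So as a group this quotient is $(\Z_q/N\Z_q)^2$.
It follows that $Q(e_q)\fD$ is trivial if $q\nmid N$.
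If $q\mid N$, it follows that $Q(e_q)\fD=\q^{\ord_q(N)}$ for one of the two primes $\q$ of $F$ above $q$.
The same holds for $\Lambda_q'$.

Let $j\in B_q^{\ast}$ induce the conjugation on $\iota_2(K_2)$.
The similitude $v\mapsto jv$ is semilinear for the non-trivial automorphism of $\KK/K_1$, which is non-trivial on $F$.
Replacing $h$ by $jh$ therefore replaces $\q$ by its conjugate.
In this way we arrange that $Q(e_q)$ and $Q'(e_q')$ generate the same ideal for all $q\neq p$.
Since all units are norms, we can rescale $e_q$ to make them equal.

A lattice in $K_{i,p}$ is free over its ring of multipliers.
Therefore, under \eqref{atp}, both $\Lambda_p$ and $\Lambda_p'$ are isomorphic to the free $\OO_p$-module $\Hom_{\Z_p}(\OO_{1,p},\OO_{2,p})$, equipped with a unit multiple of the determinant.
Every unit of $\Z_p$ is a norm from $\OO_{2,p}$.
So the two modules are isometric, and we let $e_p$ correspond to $e_p'$.
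\end{proof}

We fix these choices.
We identify $V$ with $\KK$ by means of any basis.
We identify $V'$ with $\KK'$ by letting $t_1t_2$ correspond to the map $x\mapsto t_2\Tr_{K_1'/\Q}(x\bar t_1)$.
Then $e$ and $e'$ are ideles.

\section{Comparing the two pairs}

\subsection{Artin formalism}
Embed $\Gal(M/F)\cong(\Z/2\Z)^2$ into $\mathrm{PGL}_2(\C)$.
By a theorem of Tate (see \cite{Se}, Section 6) the resulting projective representation lifts to a representation $\Pi\colon G_F\to\mathrm{GL}_2(\C)$ with finite image.
The restriction of $\Pi$ to $G_\KK$ is a sum of two characters.
They are interchanged by $\Gal(\KK/F)$, and their quotient is the quadratic character of $M/\KK$.
The same holds over $\KK'$.
Thus
$$\Ind_{\KK}^{F}\Psi\cong\Pi\cong\Ind_{\KK'}^{F}\Psi'$$
for characters $\Psi$ and $\Psi'$ of finite order.
They agree on $G_M$, where $\Pi$ is scalar.

Since $M=\KK(\sqrt a)=\KK'(\sqrt D)$, we have
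\begin{align}\label{quotient}
\Psi(x/\bar x)=\chi_a(\No_{\KK/\Q}x)\quad\text{and}\quad\Psi'(x/\bar x)=\chi_D(\No_{\KK'/\Q}x)
\end{align}
for ideles $x$ of $\KK$ and $\KK'$ respectively.
By \eqref{eta} this says that $\Psi$ restricts to $\chi$ on $S(\wh\Q)$ and that $\Psi'$ restricts to $\chi'$ on $S'(\wh\Q)$.

Let $v$ be either a prime of $F$ not dividing $p$ or the rational prime $p$.
For $\nu\in F_v^{\ast}$ we define the finite sum
$$W_v(\nu)=\sum_{x\in\OO_v/U_v,\ \beta_vx\bar x=\nu}\Psi_v(x),$$
and for $\nu\in\wh F^{\ast}$ we put $W(\nu)=\prod_vW_v(\nu_v)$.
In the same way we define $W_v'$ and $W'$.

\begin{Pro}[Equality of coefficients]\label{artin}
We have $W_v=W_v'$ for all $v$.
\end{Pro}
\begin{proof}
Let $v\nmid p$.
The projective representation is unramified at $v$.
Hence the restriction $\Pi_v$ to the decomposition group has abelian image, and $\Pi_v\otimes\omega^{-1}$ is unramified for either of its constituents $\omega$.
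So $\Psi_v=(\omega\circ\No)\cdot\Psi_0$ for an unramified character $\Psi_0$ which induces $\Pi_v\otimes\omega^{-1}$.
By Lemma \ref{tori} (b), and since all units are norms, the sum $W_v(\nu)$ runs over the integral ideals of $\KK_v$ with relative norm $(\nu/\beta_v)$.
Therefore $W_v(\nu)$ is $\omega(\nu/\beta_v)$ times the coefficient of $X^{\ord_v(\nu/\beta_v)}$ in
$$\det\bigl(1-X\cdot(\Pi_v\otimes\omega^{-1})(\mathrm{Frob}_v)\bigr)^{-1}.$$
The same description holds for $W_v'(\nu)$.

At the primes above $p$ the extensions $M/\KK$ and $M/\KK'$ are split.
Moreover $F_p=\Q_p[\sqrt{Dab}]$ contains a square root of $D$, so these primes split completely in $M/F$.
Thus $\Pi$ is scalar on their decomposition groups, and $\Psi_p=\omega\circ\No$ and $\Psi_p'=\omega\circ\No$ for one character $\omega$ of $F_p^{\ast}$.
The claim follows from \eqref{atp}.
\end{proof}

\subsection{The action of Frobenius}\label{frob}
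Let $\lambda$ be an active prime of $M$, and let $\fP$, $\p$ and $\ell$ be the primes of $\KK$, $F$ and $\Q$ below it.
We extend $\lambda$ to $\overline\Q$.
By Lemma \ref{active} its decomposition group contains an element $\varphi=\varphi_\lambda\in G_\KK$ which induces the $\ell$-th power map on the residue field.
Let $\varpi\in F_\p^{\ast}$ be the uniformizer which corresponds to $\varphi$ under local reciprocity.
We view it as an idele.

The restriction of $\varphi$ to $M$ generates $\Gal(M/\KK)$.
In particular $\varphi c\in G_{\KK'}$, and the elements $\varphi_\lambda$ for varying $\lambda$ lie in a single coset of $G_M$.
As $\Psi$ and $\Psi'$ agree on $G_M$, the root of unity
\begin{align}\label{epsilon}
\epsilon=-\frac{\Psi'(e')\,\Psi'(\varphi c)}{\Psi(e)\,\Psi(\varphi)}
\end{align}
does not depend on $\lambda$.

The curves $E_i=\C/\OO_i'$ are defined over $\overline\Q$, and their reductions $\overline E_i$ modulo $\lambda$ are supersingular.
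The group $V_\lambda=\Hom(\overline E_1,\overline E_2)\otimes\Q$ is a one-dimensional $\KK'$-vector space with a positive definite degree form.
The action on Tate modules gives a $\KK'$-linear isometry $\wh V_\lambda^{\ell}\cong\wh V'^{\ell}$.
The next result locates $V_\lambda$ inside the right hand side.
The normalization of the idele $u$ in its proof is modelled on Tate's note \cite{Ta}.

\begin{Pro}[Reciprocity]\label{frobenius}
There is an idele $u\in\wh\KK'^{\ast}$ such that
$$V_\lambda=u^{\ell}\,V',\qquad\varpi u\bar u\in F^{\ast}\qquad\text{and}\qquad\Psi'(u)=\Psi'(\varphi c)^{-1}.$$
\end{Pro}
\begin{proof}
Choose $u$ with $\art(u)=(\varphi c)^{-1}$ on $\KK'^{\mathrm{ab}}$.
Then $\art(\varpi u\bar u)=c$ on $F^{\mathrm{ab}}$.
Let $\delta\in F^{\ast}$ be negative with positive conjugate.
As a finite idele it satisfies $\art(\delta)=c$.
So $\varpi u\bar u/\delta$ lies in the closure of the totally positive elements of $F^{\ast}$.
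Every element of this closure is the product of an element of $F^{\ast}$ and the square of an element $u_0$ of the closure of $\OO_F^{\ast}$.
Dividing $u$ by such an element $u_0$ does not change $\art(u)$.
We may thus assume that $\varpi u\bar u\in F^{\ast}$.

Let $\sigma_i$ generate $\Gal(\KK'/K_i')$ and put $u_i=uu^{\sigma_i}$.
Then $\art(u_i)=(\varphi c)^{-1}$ on the maximal abelian extension of $K_i'$.
We identify the rational adelic Tate module of $E_i$ with $\wh K_i'$.
By the main theorem of complex multiplication (\cite{Sh}, Theorem 5.4) the map on Tate modules induced by $\varphi c$ is multiplication by $u_i$, followed by a quasi-isogeny $E_i\to E_i^{\varphi c}$.
The map induced by $c$ is $x\mapsto\bar x$, followed by an isomorphism $E_i\to E_i^{c}$.
Hence the map induced by $\varphi=(\varphi c)c$ is $x\mapsto u_i\bar x$, followed by a quasi-isogeny $E_i\to E_i^{\varphi}$.
On the torsion prime to $\ell$ it reduces to the Frobenius isogeny of $\overline E_i$.
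We conclude that there is an element $j_i\in\End(\overline E_i)\otimes\Q$ which acts on $\wh K_i'^{\ell}$ by
$$j_i(x)=u_i\bar x.$$

The space $V_\lambda$ is stable under $v\mapsto j_2\circ v$ and $v\mapsto v\circ j_1$.
Under our identification $V'=\KK'$ these maps are
$$v\longmapsto u_2v^{\sigma_1}\quad\text{and}\quad v\longmapsto u_1v^{\sigma_2}.$$
Write a generator of $V_\lambda$ as $u^{\ell}z$ with $z\in(\wh\KK'^{\ell})^{\ast}$.
We see that $u^{\sigma_1}u^{\sigma_2}z^{\sigma_i}/z$ lies in $\KK'^{\ast}$ for $i=1,2$.
Away from $\ell$ the idele $u^{\sigma_1}u^{\sigma_2}=(u\bar u)^{\sigma_1}$ is an element of $F^{\ast}$.
So $\sigma\mapsto z^{\sigma}/z$ is a cocycle of $\Gal(\KK'/\Q)$ with values in $\KK'^{\ast}$.
By Hilbert's Theorem 90 we may change the generator so that $z\in(\wh\Q^{\ell})^{\ast}$.

The value $z^2u\bar uQ'(1)$ of $Q'$ at the generator lies in $F^{\ast}$.
Hence $z^2$ is rational.
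It is a square at all primes but $\ell$, and so it is a square.
After another change of the generator we have $z^2=1$.
Extend $z$ by $1$ at $\ell$.
Then $z=\eta'(1,z)$ lies in $U'$, so that $z\bar z=1$ and $\Psi'(z)=1$.
The idele $uz$ has the required properties.
\end{proof}

For totally positive $\nu\in F$ we put
$$A_\lambda(\nu)=\tfrac12\bigl(\ord_\p(\nu\fD)+1\bigr)\cdot W(\nu\varpi^{-1}).$$
It vanishes unless $\nu$ lies in the fractional ideal generated by $\beta$.
So all sums below over totally positive $\nu$ of given trace are finite.

\subsection{The indefinite pair}
We call $m\geq1$ \emph{admissible} if it is prime to $N$ and all its prime factors split in $K_2'$.
For a prime $\lambda$ of $M$ let $(Z_n\cdot T_mY')_\lambda$ be the intersection number of the closures of the two divisors in the usual integral model of $X_0(N)$ over $\OO_M$.
A point of intersection gives an elliptic curve with complex multiplication by both $K_1'$ and $K_2'$.
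Such a curve is supersingular, and its characteristic splits in neither field.
In particular, the closures are disjoint above $NDp$.

\begin{Pro}\label{indefinite}
For $m$ admissible and $\lambda$ active we have
$$(Z_n\cdot T_mY')_\lambda=\Psi'(e')\Psi'(\varphi c)\sum_{\nu\gg0,\ \Tr\nu=m}A_\lambda(\nu).$$
\end{Pro}
\begin{proof}
Let $\breve\OO$ be the ring of integers of the completed maximal unramified extension of $M_\lambda$.
Since $\ell\nmid Npm$, all points of $Z_n$ and $T_mY'$ come from $\Gamma_0(N)$-structures over $\breve\OO$.
The intersection number of two distinct such sections is $\frac12\sum_{k\geq1}|\mathrm{Isom}_{\breve\OO/\lambda^k}|$ (see \cite{GZ}, Chapter III, and \cite{Co}, Theorem 4.1).
Subgroups of order $m$ are constant over $\breve\OO$, and so
$$(x_n'(t_1)\cdot T_my'(t_2))_\lambda=\tfrac12\sum_{v}k(v).$$
Here $v$ runs through the isogenies of degree $m$ between the reductions which respect the level structures, and $k(v)$ is the largest $k$ such that $v$ lifts to $\breve\OO/\lambda^k$.

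We use two results of Howard and Yang (\cite{HY}, Lemma 2.11 and Theorem 2.26).
\begin{itemize}
\item The $\OO_\ell'$-module $\Hom(\overline E_1,\overline E_2)\otimes\Z_\ell$ has a generator whose value under $Q'$ generates $\p\fD^{-1}$.
\item If $Q'(v)=\nu$, then $k(v)=\frac12(\ord_\p(\nu\fD)+1)$.
\end{itemize}
Their reflex prime is our $\p$, because $K_i'$ acts on the Lie algebra of $E_i$ through its inclusion in $\C$.
Their lengths are taken over $\KK'$, over which $M$ is unramified.
They work with maximal orders, but both statements are unaffected by an isogeny of $p$-power degree.

Let $\Lambda_\lambda\subset\wh V_\lambda$ be the product of $\Lambda'^{\ell}$ and the module in the first statement.
For $t\in T'(\wh\Q)$ the identity of $\C$ induces quasi-isogenies $E_i\to\C/t_i\OO_i'$, whose degrees agree for $i=1,2$.
They identify the homomorphisms between the reductions of $x_n'(t_1)$ and $y'(t_2)$ isometrically with $V_\lambda\cap\eta'(t)\Lambda_\lambda$.
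It remains to show for every totally positive $\nu$ that
\begin{align}\label{count}
\sum_{t\in\mathcal C'}\tfrac12\bigl|\{v\in V_\lambda\cap\eta'(t)\Lambda_\lambda:Q'(v)=\nu\}\bigr|\,\chi'(t)=\Psi'(e')\Psi'(\varphi c)\,W'(\nu\varpi^{-1}),
\end{align}
since $W'=W$ by Proposition \ref{artin}.

Take $u$ as in Proposition \ref{frobenius}.
Write a non-zero $v\in V_\lambda$ as $u^{\ell}\gamma$ with $\gamma\in V'$.
The idele $x_v=u\gamma/e'$ satisfies
$$\beta x_v\bar x_v=Q'(v)\varpi^{-1}\quad\text{and}\quad\Psi'(x_v)^{-1}=\Psi'(e')\Psi'(\varphi c).$$
If $\nu$ is not represented by $V_\lambda$, then the totally positive element $\nu/Q'(v)$ is not a norm from $\KK'$.
By Hasse's theorem it fails to be a norm at some finite place, and both sides of \eqref{count} vanish.

Now let $\nu=Q'(v)$.
By Lemma \ref{unfold} the left hand side is the sum of $\chi'(v/w)$ over the $w\in\Lambda_\lambda/U'$ with $Q'(w)=\nu$.
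All primes of $F$ above $\ell$ are inert in $\KK'$, so $S'(\Q_\ell)=U_\ell'$.
Thus there is at most one choice for $w_\ell$.
It exists if and only if $\nu\in\p\fD^{-1}$ above $\ell$, that is, if and only if $x_{v,\ell}\in\OO_\ell'$.
Hence $w\mapsto x=(w^{\ell}/e'^{\ell},x_{v,\ell})$ is a bijection onto the set of $x\in\wh\OO'/U'$ with $\beta x\bar x=\nu\varpi^{-1}$.
As $\chi'$ is quadratic, we have $\chi'(v/w)=\Psi'(x/x_v)$.
This proves \eqref{count}.
\end{proof}

\subsection{The definite pair}
We write $\Gamma_n$ additively.
For $s\in S(\wh\Q)$ we denote by $[s]\in\Gamma_n$ the first component of its class in $\mathcal C$.
For totally positive $\nu\in F$ put
$$d(\nu)=\sum_{t\in\mathcal C}\tfrac12\bigl|\{v\in V\cap\eta(t)\Lambda:Q(v)=\nu\}\bigr|\,\chi(t)\cdot t_1\in\Gamma_n.$$
Since $\eta(t)\Lambda=\iota_2(t_2)h\wh Rg_n^{-1}\iota_1(t_1)^{-1}$, formula \eqref{brandt} gives
\begin{align}\label{sumd}
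\sum_{t\in\Gamma_n}\pair{T_mx_n(t),Y}\cdot t=\sum_{\nu\gg0,\ \Tr\nu=m}d(\nu).
\end{align}

\begin{Pro}\label{definite}
The numbers $a_\lambda(\nu)=-\Psi(e)\Psi(\varphi_\lambda)A_\lambda(\nu)$ are integers, and
$$2\,d(\nu)=\sum_{\lambda\ \mathrm{active}}a_\lambda(\nu)\cdot[\fl_\lambda].$$
\end{Pro}
\begin{proof}
We apply Lemma \ref{unfold} and write $w=xe$.
As $\chi(v_\nu/w)=\Psi(w/v_\nu)=\Psi(xe)$, we get
\begin{align}\label{dnu}
d(\nu)=\sum_{x\in\wh\OO/U,\ \beta x\bar x=\nu}\Psi(xe)\cdot[v_\nu/xe],
\end{align}
where all coefficients $\Psi(xe)$ are $\pm1$.
If $V$ does not represent $\nu$, then $d(\nu)=0$ and the sum is empty by Hasse's theorem.

The element $\nu/Q'(1)$ is negative at exactly one real place.
By the product formula there is a prime $\p$ of $F$ at which it is not a norm from $\KK'$.
Since $\beta=e'\bar e'Q'(1)$, this means that $\p$ is inert in $\KK'$ and that $k=\ord_\p(\nu/\beta)$ is odd.
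By Lemmas \ref{active} and \ref{lattices} we have $\p\nmid Np$ and $k=\ord_\p(\nu\fD)$.
Moreover $W_\p(\nu)=W_\p'(\nu)=0$.
So $a_\lambda(\nu)=0$ unless $\lambda$ lies above $\p$.

If $\p$ is inert in $\KK$, it is not active and the sum \eqref{dnu} is empty.
If $k<0$, both sides vanish as well.
We may therefore assume that $\p$ is active and $k>0$.
Let $\lambda$ be either of the two primes of $M$ above $\p$, with $\fP$, $\varphi$ and $\varpi$ as in Section \ref{frob}.
It suffices to prove that $a_\lambda(\nu)$ is an integer and that $d(\nu)=a_\lambda(\nu)[\fl_\lambda]$.

In $\KK_\p=\KK_\fP\times\KK_{\overline\fP}=F_\p\times F_\p$ the possible components of $x$ at $\p$ are
$$x_\p=(\varpi^{i},\varpi^{-i}\nu/\beta_\p),\qquad0\leq i\leq k.$$
Increasing $i$ by one multiplies $x$ by $x_0/\bar x_0$, where $x_0=(\varpi,1)$.
Since $\fP$ is inert in $M$, this changes the sign of $\Psi(xe)$ by \eqref{quotient}.
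By \eqref{eta} it subtracts $[\fl_\lambda]$ from $[v_\nu/xe]$.
We fix the components of $x$ away from $\p$ and group the values of $i$ into the pairs $\{0,1\},\ldots,\{k-1,k\}$.
Each pair contributes $[\fl_\lambda]$ times the sign belonging to $i=0$.
Hence $d(\nu)$ is the multiple of $[\fl_\lambda]$ by the integer
$$\tfrac12(k+1)\cdot\Psi(e)\,\Psi_{\overline\fP}(\nu/\beta_\p)\prod_{v\neq\p}W_v(\nu).$$
Finally, $W_\p(\nu\varpi^{-1})$ is an alternating sum of $k$ terms, and $k$ is odd.
So it is equal to its first term $\Psi_{\overline\fP}(\nu/\beta_\p\varpi)$.
The claim follows from $\Psi_{\overline\fP}(\varpi)=-\Psi_\fP(\varpi)=-\Psi(\varphi)$.
\end{proof}

\begin{Thm}[Class of the intersection ideal]\label{ideal}
There is a sign $\epsilon_n\in\{\pm1\}$ such that for all admissible $m$ the equality
$$\sum_{\lambda\nmid p}(Z_n\cdot T_mY')_\lambda\cdot[\No_{M/K}\lambda]=4\epsilon_n\sum_{t\in\Gamma_n}\pair{T_mx_n(t),Y}\cdot t$$
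holds in $\Gamma_n=\Pic(\OO_{p^n})$, where $\lambda$ runs through the primes of $M$.
\end{Thm}
\begin{proof}
Suppose that the divisors meet at a prime $\lambda\mid\ell$ which is not active.
Then $\ell$ is inert in $K$, and the class of $\No_{M/K}\lambda$ is trivial.
For active $\lambda$, Proposition \ref{indefinite} says that
$$(Z_n\cdot T_mY')_\lambda=\epsilon\sum_{\nu\gg0,\ \Tr\nu=m}a_\lambda(\nu)$$
with the root of unity $\epsilon$ of \eqref{epsilon}, which depends neither on $\lambda$ nor on $m$.
The left hand side and the sum are integers.
If $\epsilon\neq\pm1$, they always vanish, and we may replace $\epsilon$ by $1$.
Now multiply by $[\No_{M/K}\lambda]=2[\fl_\lambda]$, sum over $\lambda$ and apply Proposition \ref{definite} and \eqref{sumd}.
\end{proof}

\section{Conclusions}
Consider the Heegner points $P^{+}=\pi_\ast Y'$ and $P^{-}=\pi_\ast Z_0$ in $E(M)$.
The point $P^{+}$ is defined over $\Q(\sqrt a)$.
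The point $P^{-}$ is defined over $\Q(\sqrt D,\sqrt b)$, and the automorphism which negates both square roots acts on it by $-1$.
The groups $E^{a}(\Q)$ and $E^{b}(\Q)$ are finite by Lemma \ref{twists} and Kolyvagin's theorem (cf.~\cite{Ko}).
Hence both points lie in $E(K)\otimes\Q$, and $cP^{\pm}=\pm P^{\pm}$ there.

Let $\hat h$ be the N\'eron--Tate height, normalized with respect to a quadratic field.
We apply the explicit Waldspurger formula to $(K_2,\chi)$ and the explicit Gross--Zagier formula to $(K_2',1)$ and $(K_1',\chi')$.
By \cite{CST}, Theorems 1.2 and 1.1, they read
\begin{align}
L(E^{a},1)L(E^{b},1)&=\frac{\Omega}{\sqrt{|ab|}}\cdot\frac{f(Y)^2}{\pair{f,f}},\label{wald}\\
L'(E,1)L(E^{a},1)&=\frac{\Omega}{\sqrt{|a|}}\cdot\frac{\hat h(P^{+})}{\deg\pi},\label{gzplus}\\
L'(E^{D},1)L(E^{b},1)&=\frac{\Omega}{\sqrt{|Db|}}\cdot\frac{\hat h(P^{-})}{\deg\pi}.\label{gzminus}
\end{align}
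In particular $f(Y)\neq0$.

\begin{Lem}\label{projector}
There are an integer $\kappa\geq1$ and a $\Z$-linear combination $\tau$ of the $T_m$ with $m$ admissible such that
\begin{itemize}
\item $\pair{\tau x,y}=\kappa\deg\pi\cdot f(x)f(y)/\pair{f,f}$ for all $x,y\in\Z[X]$ and
\item the divisor $\tau Y'$ has degree zero and class $\pi^{\ast}(\kappa P^{+})$.
\end{itemize}
\end{Lem}
\begin{proof}
Suppose that a newform of weight two and level dividing $N$ has the same eigenvalues as $E$ at all admissible primes.
Then the two Galois representations agree on $G_{K_2'}$, so the form belongs to $E$ or to $E^{a}$.
The latter is impossible, because $E^{a}$ has bad reduction at the primes dividing $a$.
Moreover $a_q\neq q+1$ for all $q\nmid N$.
Therefore some rational polynomial in the $T_q$ with $q$ admissible is $1$ on the eigensystem of $E$ and $0$ on all other cuspidal eigensystems of level $N$ and on the system $(q+1)_q$.

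This polynomial acts on $\Q[X]$ as the orthogonal projection to the line of $f$, and on $J_0(N)$ up to isogeny as $\pi^{\ast}\pi_\ast/\deg\pi$.
It kills the cusp $\infty$.
We let $\tau$ be its product with $\kappa\deg\pi$ for a sufficiently divisible $\kappa$.
\end{proof}

\begin{Lem}\label{euler}
We have $\pi_\ast Z_n=u_nP^{-}$ for integers $u_n$ which satisfy
$$(1-p\alpha^{-2})\lim_n\alpha^{-n}u_n=\EE_p.$$
\end{Lem}
\begin{proof}
The prime $p$ decomposes in $K_1'$ as in $K$, and $\chi'=\chi_b\circ\No$ is trivial on the primes above it.
The usual Hecke relations for Heegner points thus give
$$T_pZ_0=Z_1+(1+\chi_D(p))Z_0,\qquad T_pZ_1=Z_2+(p-\chi_D(p))Z_0$$
and $T_pZ_n=Z_{n+1}+pZ_{n-1}$ for $n\geq2$.
Define $u_n$ by $u_0=1$ and the same recursion with $a_p$ in place of $T_p$.
One computes $u_2-p\alpha^{-1}u_1=\alpha^2\EE_p$.
By induction $u_n-p\alpha^{-1}u_{n-1}=\alpha^n\EE_p$ for all $n\geq2$, and we conclude as in Lemma \ref{limit}.
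\end{proof}

\begin{Thm}[Anticyclotomic height formula]\label{derivative}
We have
$$\Theta'(0)\cdot\frac{f(Y)}{\pair{f,f}}=\pm\,\EE_p\cdot\frac{\pair{P^{-},P^{+}}_\rho}{\deg\pi}.$$
\end{Thm}
\begin{proof}
For $n\geq2$ we evaluate \eqref{height} with the element $\xi_n=[Z_n,\tau Y']\in\PP(M)$.
It lies above $(u_nP^{-},\kappa P^{+})$.
As $[M:K]=4$, the total is $4\kappa u_n\pair{P^{-},P^{+}}_\rho$.

\emph{Places away from $p$.}
We claim that $\ord_\lambda(\xi_n)=(Z_n\cdot\tau Y')_\lambda$.
This is clear if $\lambda\nmid N$.
If $\lambda\mid N$, the points $x_n'(t)$ have ordinary reduction.
The part of their level structure at the residue characteristic is multiplicative for all $t$ or \'etale for all $t$, according to whether $\lambda$ divides $\n_1$ or not.
So they all reduce to smooth points of one component of the fibre (cf.~\cite{GZ}, Chapter III).
After resolving the singularities of the model, the closure of $Z_n$ therefore has degree zero on every component.
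This proves the claim.

We apply $\rho$ to Theorem \ref{ideal} and use Lemma \ref{projector}.
This gives
$$\sum_{\lambda\nmid p}\ord_\lambda(\xi_n)\,\rho(\No_{M/K}\lambda)\equiv4\epsilon_n\kappa\deg\pi\cdot\frac{f(Y)}{\pair{f,f}}\cdot\vartheta_n\mod p^{n-2}.$$

\emph{Places above $p$.}
We claim that $\psi_\lambda(\xi_n)$ tends to zero for $\lambda\mid p$.
Let $H_n'$ be the ring class field of $K_1'$ of conductor $p^n$ and put $H_n=MH_n'$.
The primes dividing $a$ are unramified in $H_n'$, so $H_n'\cap M=K_1'(\sqrt D)$.
Thus $\Gal(H_n/M)$ is the kernel of $\chi'$.
If $\chi'(t_0)=-1$, then $\xi_n$ is the sum of the conjugates of
$$\zeta_n=[x_n'(1)-x_n'(t_0),\tau Y']\in\PP(H_n).$$
The closures of these two divisors are disjoint above $p$.
So $\zeta_n$ is integral at every place $w\mid\lambda$ of $H_n$.
The primes above $p$ are totally ramified in $H_n'/H_0'$.
Hence the residue fields of the places $w$ are bounded, and Lemma \ref{norms} applies with an integer $k$ that is independent of $n$.

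Let $u\in M_\lambda^{\ast}$ be the norm of a unit of $H_{n,w}$.
The field $M_\lambda$ is a completion of $K_1'$ and also of $K$, and we view $u$ as an idele of either field with a single non-trivial component.
As an idele of $K_1'$ it is a unit and a norm from $H_n'$.
The global units of $K_1'$ are $\pm1$, so $u$ is a unit of the order of conductor $p^n$.
We use \eqref{atp}, taking for $r$ the image of $\sqrt b$ in $M_\lambda$.
It shows that, as an idele of $K$, the element $u$ lies in $\wh\OO_{p^n}^{\ast}$.
Hence $\rho_\lambda(u)\in p^{n-2}\Z_p$.
Summing Lemma \ref{norms} over $w\mid\lambda$ gives $k^2\psi_\lambda(\xi_n)\in p^{n-2}\Z_p$, which proves the claim.

Altogether the difference
$$u_n\pair{P^{-},P^{+}}_\rho-\epsilon_n\deg\pi\cdot\frac{f(Y)}{\pair{f,f}}\cdot\vartheta_n$$
tends to zero.
We multiply it by $(1-p\alpha^{-2})\alpha^{-n}$ and pass to a subsequence on which $\epsilon_n$ is constant.
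The theorem follows from Lemmas \ref{limit} and \ref{euler}.
\end{proof}

\begin{Thm}[Leading term in rank two]\label{main}
Let $E/\Q$ be an elliptic curve of conductor $N$ and root number $-1$, and let $p$ be a prime of good ordinary reduction.
Let $K$ be an imaginary quadratic field of discriminant $D$ prime to $N$ such that $N^{-}$ is a squarefree product of an odd number of primes.
Then $L_p(0)=L_p'(0)=0$, and the following holds.
\begin{enumerate}[(a)]
\item If $L(E/K,s)$ vanishes to order exactly two at $s=1$, then
$$L_p''(0)=\EE_p^{2}\cdot\frac{\sqrt{|D|}\,L''(E/K,1)}{\Omega_{E/K}\,\Reg_\infty(E/K)}\cdot\Reg_\rho(E/K),$$
and the quotient in this formula is a rational number.
\item If it vanishes to higher order, then $\Theta'(0)=0$ and $L_p''(0)=0$.
\end{enumerate}
\end{Thm}
\begin{proof}
We have $\Theta(0)=0$ by \eqref{value}.
Put
$$C=\frac{\Omega}{\Omega_{E/K}}\cdot\frac{\pair{f,f}}{(\deg\pi)^2f(Y)^2}\in\Q^{\ast}.$$
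The square of Theorem \ref{derivative} gives
$$\tfrac12L_p''(0)=-\frac{\Omega}{\Omega_{E/K}}\cdot\frac{\Theta'(0)^2}{\pair{f,f}}=-\EE_p^2\,C\,\pair{P^{-},P^{+}}_\rho^2.$$
Multiplying \eqref{gzplus} by \eqref{gzminus} and dividing by \eqref{wald} gives
$$\tfrac12\sqrt{|D|}\,L''(E/K,1)/\Omega_{E/K}=C\,\hat h(P^{+})\,\hat h(P^{-}).$$
In case (b) one of the two points is therefore torsion, and the claim follows.

In case (a) both points have infinite order, and they form a basis of $E(K)\otimes\Q$ by \cite{GZ} and \cite{Ko}.
The action of $c$ shows that they are orthogonal for the N\'eron--Tate pairing and isotropic for $\pair{\ ,\ }_\rho$.
So the Gram determinants of this basis are $\hat h(P^{+})\hat h(P^{-})$ and $-\pair{P^{-},P^{+}}_\rho^2$.
They differ from $\Reg_\infty(E/K)$ and $\Reg_\rho(E/K)$ by the same non-zero rational square.
\end{proof}

\begin{Rem}
Part (a) is the leading term formula of \cite{BD96}, Conjecture 4.1, in the form given to it in \cite{Di}, where the order of the Tate--Shafarevich group is replaced by its analytic order.
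The two orders agree if the classical Birch and Swinnerton-Dyer formula holds for $E$ and $E^{D}$ over $\Q$.
A proof of that formula in rank at most one has been announced in \cite{OAI}; we do not use it.
\end{Rem}

\begin{Rem}
For certain CM curves of rank two, Calonge Fabregat compares the constants in the cyclotomic and anticyclotomic leading terms of Katz's measure (cf.~\cite{CF}).
He uses the two-variable main conjecture and assumes that the cyclotomic regulator does not vanish.
Neither a second variable nor a main conjecture enters the proof above.
\end{Rem}

\begin{Cor}[Order of vanishing]\label{converse}
Drop the assumption on the root number.
The function $L_p$ vanishes to order exactly two at $s=0$ if and only if $L(E,s)$ and $L(E^{D},s)$ have simple zeros at $s=1$ and $\Reg_\rho(E/K)\neq0$.
In that case $E(K)$ has rank two and the Tate--Shafarevich group of $E/K$ is finite.
\end{Cor}
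\begin{proof}
Let $w$ be the root number of $E/\Q$.
An element of $B^{\ast}$ which induces the conjugation on $K$ reverses the orientation of the Gross points at all primes dividing $N$.
The product of the Atkin--Lehner involutions acts on $f$ by $w$.
This gives the functional equation $\Theta(-s)=w\exp(\gamma s)\Theta(s)$ with some $\gamma\in\Z_p$ (cf.~\cite{BD96}, Section 2).
If $w=1$, the order of $\Theta$ cannot be one, and neither condition holds.
If $w=-1$, we apply Theorem \ref{main} and note that $\EE_p\neq0$ because $|a_p|\leq 2\sqrt p$.
The last claim is the theorem of Gross--Zagier and Kolyvagin.
\end{proof}

\end{document}
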